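\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bH}{\mathbf{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Emission of solitons by small solutions of the cubic\\ Schr\"odinger equation with a trapping potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on the line with a compactly supported potential that has two bound states. Small localized solutions are expected to split into a standing wave and a decaying radiation. We prove that this is false for an explicit open class of potentials, which contains square wells. If a localized function is orthogonal to neither bound state, then all its small multiples generate solitons, and the solution does not decay along their rays. The same happens for arbitrarily small smooth, compactly supported perturbations of any small ground state. To leading order, the amplitudes and velocities of these solitons are given by the zeros of a parabolic cylinder function. The proof combines the Fermi golden rule with the Lax pair that the equation possesses outside the support of the potential.
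\end{abstract}

\section{Introduction}\label{S1}

This article concerns the large time behavior of small solutions to the focusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
\left\{\begin{array}{c}
i\partial_tu=Hu-|u|^2u,\quad x\in\R,\ t>0,\\
u(0,x)=u_0(x),\quad x\in\R,
\end{array}\right.
\end{equation}
where $H=-\frac12\partial_x^2+V$ and $V$ is real. It models a light beam in a planar Kerr medium with a defect, or an attractive condensate in a trap of finite depth. For bounded $V$ the problem is globally well posed in $\bH^1$, and mass and energy are conserved (\cite{Caz}). Our data are small in $\Sigma=\{f\in\bH^1:xf\in\bL^2\}$.

For $V=0$ the equation is integrable (\cite{ZS}) and has the solitons
\begin{equation}\label{sol}
A\operatorname{sech}(A(x-vt))\,e^{ivx+i(A^2-v^2)t/2}.
\end{equation}
They can be arbitrarily small in $\bH^1$, but their $\bL^1$ norm is always $\pi$. The weight in $\Sigma$ rules them out, and solutions with small data in $\Sigma$ decay like $t^{-1/2}$ in $\bL^\infty$ (\cite{HN}).

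A potential is called exceptional if $Hf=0$ has a nonzero bounded solution, and generic otherwise. For generic potentials without bound states, the same decay and modified scattering were proved in \cite{N1,GPR,CP1,St}. Exceptional potentials without bound states were treated under symmetry assumptions in \cite{Del,N2,CP2}, and without them, for exponentially long times, in \cite{Pol}. In \cite{N2}, Naumkin singled out potentials with bound states as an open problem, even in the generic case.

When $H$ has eigenvalues, small standing waves $Q$ bifurcate from them. The natural replacement for decay is then
\begin{equation}\label{conj}
u(t)=Q(t)+\eta(t),\qquad\|\eta(t)\|_{\bL^\infty}\to0\quad\text{as }t\to\infty,
\end{equation}
with $Q(t)$ in the family of standing waves. With several eigenvalues, the mechanism behind \eqref{conj} is the Fermi golden rule (\cite{Sig,BP}): the discrete modes excite the continuous spectrum through the nonlinearity and lose energy to it. For two bound states in dimension three, this picture was established in \cite{TY,SW}. On the line, it is known for one bound state and high powers (\cite{Miz}), and G.~Chen \cite{Chen} proved it for the cubic equation with a generic potential and one bound state. Related theorems for solitary waves without internal modes appear in \cite{CG,LL}. For the cubic equation with several bound states, Cuccagna and Maeda \cite{CM2} proved, under spectral assumptions, convergence to a standing wave locally in space. Martel's theorem \cite{Mar} on solitary waves with an internal mode is also local in space, and the dispersive estimates of \cite{DM} for the $\phi^4$ kink hold for long but finite times. See \cite{Ger} for a survey.

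We show here that \eqref{conj} fails for \eqref{nls} with two bound states. It fails for an open set of potentials and for typical small data, however smooth and localized they are. The radiation produced by the Fermi golden rule contains solitons.

We work with the following potentials.

\begin{condition}\label{C}
The potential $V\in\bL^\infty$ is generic and vanishes outside an interval $[-R,R]$. The operator $H$ has exactly two eigenvalues $e_1<e_2<0$, with real normalized eigenfunctions $\phi_1,\phi_2$, and
\[
\omega_*:=2e_2-e_1>0,\qquad d:=\int\left(\phi_1^4-8\phi_1^2\phi_2^2+4\phi_2^4\right)dx\neq0.
\]
\end{condition}

Let $f_\pm(x,\kappa)$ be the solutions of $Hf=\frac12\kappa^2f$ that equal $e^{\pm i\kappa x}$ near $\pm\infty$, and let $T(\kappa)$ be the transmission coefficient. Put
\begin{equation}\label{const}
k=\sqrt{2\omega_*},\quad G=\phi_1\phi_2^2,\quad
c_\pm=\frac{iT(k)}{k}\int f_\mp(x,k)G(x)\,dx,\quad
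\alpha_\pm=\frac dk\,\frac{|c_+|^2+|c_-|^2}{|c_\pm|^2}.
\end{equation}
The usual Fermi golden rule condition says that $c_+$ and $c_-$ do not both vanish. For an even potential satisfying it, $\alpha_\pm=2d/k$.

\begin{remark}\label{Rex}
The square wells $V=-\frac12\ell^2\mathbf 1_{[-1,1]}$ with $\ell$ slightly larger than $\pi/2$ satisfy Condition \ref{C}, with $c_\pm\neq0$ and $0<\alpha_\pm<1$. This is checked in Section \ref{S7}. These properties are stable under bounded perturbations that are small in $\bL^1$ and supported in a fixed interval. Hence there are also smooth and non-symmetric examples.
\end{remark}

The soliton content of a function $q$ is read from the Zakharov--Shabat system
\begin{equation}\label{zs}
\partial_x\psi=\mathbf A\psi,\qquad \mathbf A=\begin{pmatrix}-i\zeta&q\\-\bar q&i\zeta\end{pmatrix}.
\end{equation}
A point $\zeta$ of the upper half-plane $\C_+$ is called an eigenvalue of $q$ if \eqref{zs} has a nonzero solution in $\bL^2$. The eigenvalue of \eqref{sol} is $(-v+iA)/2$. We say that $u$ \emph{emits a soliton} with velocity $v\ne0$ and amplitude $A>0$ if, for every $\gamma\in(0,|v|)$, the function $u(t)\mathbf 1_{\{|x-vt|<\gamma t\}}$ has an eigenvalue that tends to $(-v+iA)/2$ as $t\to\infty$.

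For real $\alpha\neq0$, let $\mathcal Z(\alpha)$ be the set of $\lambda\in\C_+$ for which the solution of
\begin{equation}\label{model}
\frac{d\chi}{d\tau}=\begin{pmatrix}i\lambda&e^{-i\alpha\tau^2/2}\\-e^{i\alpha\tau^2/2}&-i\lambda\end{pmatrix}\chi
\end{equation}
with $\chi(0)=(0,1)$ tends to zero as $\tau\to+\infty$.

Finally, for small $z\in\C$ let $Q(z)=z\phi_1+O(|z|^3)$ be the nonlinear ground state with $\int Q(z)\phi_1=z$ (see Section \ref{S4}). To a small datum $u_0\in\Sigma$ we associate
\[
\ep=\Big|\int u_0\phi_1\Big|,\qquad h=u_0-Q\Big(\int u_0\phi_1\Big),\qquad\delta=\Big|\int h\phi_2\Big|.
\]

\begin{theorem}\label{T}
Let $V$ satisfy Condition \ref{C}. Fix a sign for which $c_\pm\neq0$, a point $\lambda_0\in\mathcal Z(\alpha_\pm)$ and a number $K\ge1$. There is $\ep_0>0$ such that, whenever
\begin{equation}\label{data}
\ep<\ep_0,\qquad0<\delta\le K\ep,\qquad\|h\|_\Sigma\le K\delta,
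\end{equation}
the solution of \eqref{nls} emits a soliton with
\begin{equation}\label{par}
A=2|c_\pm|\,\ep\delta^2\left(\Im\lambda_0+o(1)\right),\qquad
\pm v=k_0-2|c_\pm|\,\ep\delta^2\left(\Re\lambda_0+o(1)\right).
\end{equation}
Here $k_0=k+O(\ep^2)$ does not depend on $\lambda_0$, and $o(1)\to0$ as $\ep\to0$, uniformly under \eqref{data}. In particular, for every $\gamma>0$,
\begin{equation}\label{nodecay}
\liminf_{t\to\infty}\ \sup_{|x-vt|<\gamma t}|u(t,x)|\ge A/2.
\end{equation}
The set $\mathcal Z(\alpha)$ has at least $n\geq1$ points if $0<|\alpha|\le3/(4n-2)$.
\end{theorem}

\begin{corollary}\label{Cor}
Let $V$ satisfy Condition \ref{C}, with $c_\pm\ne0$ and $|\alpha_\pm|\le3/2$ for one of the signs. Let $\varphi\in\Sigma$ and $\int\varphi\phi_2\neq0$. Consider the data
\begin{itemize}
\item[(a)] $u_0=s\varphi$ with $0<|s|<\ep_1$, if $\int\varphi\phi_1\ne0$;
\item[(b)] $u_0=Q(z)+s\varphi$ with $0<|s|\le|z|<\ep_1$, if $\int\varphi\phi_1=0$.
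\end{itemize}
If $\ep_1=\ep_1(V,\varphi)$ is small enough, then the solution emits a soliton and
\[
\liminf_{t\to\infty}\|u(t)\|_{\bL^p(|x|>kt/2)}>0\qquad\text{for all }2<p\le\infty.
\]
Thus \eqref{conj} does not hold.
\end{corollary}

\begin{remark}
(i) In case (b) the ground state is fixed, $s$ is arbitrarily small, and $\varphi$ can be taken in $C_0^\infty$. So no weight or regularity assumption on the perturbation restores \eqref{conj}. The ground state remains orbitally stable. Since the solitons leave every bounded set, there is no conflict with \cite{CM2}.

(ii) The numbers $\alpha_\pm$ depend on $c_\pm$ only through their ratio. A weak coupling to the continuous spectrum makes the solitons smaller, but does not remove them.

(iii) The constant $3/2$ is not optimal. We do not prove that the solitons in \eqref{par} are the only ones, and we do not exclude that one of them travels together with others of the same velocity. Accordingly, we claim the convergence of the eigenvalue and \eqref{nodecay}, but not convergence to the profile \eqref{sol}.

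(iv) The compact support of $V$ and the pure cubic nonlinearity are needed for the Lax pair. Exceptional potentials with bound states are not covered.
\end{remark}

The proof follows the mechanism of emission. Write $u\approx z_1\phi_1+z_2\phi_2$. The source $z_2^2\bar z_1G$ oscillates with a frequency near $\omega_*>0$, and it radiates a wave of amplitude about
\[
\mu=\ep\delta^2.
\]
The discrete modes then lose mass at a rate of order $\mu^2$, and the frequency of the source drifts at a rate of the same order. On the time scale $1/\mu$ the emitted pulse therefore has area and chirp of order one, no matter how small the data are. Its envelope is $e^{-i\alpha\tau^2/2}$, $\tau>0$, with $\alpha=\alpha_\pm$.

We observe this pulse at a point outside the support of $V$ and insert it into the time equation of the Lax pair, as Fokas and Its did for solitons generated by boundary data (\cite{FI,FIS}). The limiting equation is \eqref{model}, which is the Landau--Zener system (\cite{Zen}) on a half-line. An eigenvalue of \eqref{model} makes the Jost function of \eqref{zs} exponentially small at one point of $\C_+$.

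The dynamics is controlled only up to times of order $(\ep\delta)^{-2}$, whereas a soliton of amplitude $\mu$ evolves on the much longer scale $\mu^{-2}$. We pass to infinite time by means of an almost monotonicity property of the Jost function (Lemma \ref{L1}). It needs only bounds for $u$ in $\bL^2\cap\bL^\infty$, and it shows that nothing emitted later can destroy the eigenvalue.

Section \ref{S2} collects the linear theory. In Section \ref{S3} we state three lemmas and deduce Theorem \ref{T} from them. Their proofs occupy Sections \ref{S4} to \ref{S7}.

We write $\langle x\rangle=(1+x^2)^{1/2}$, $\|f\|_\pm=\|\langle x\rangle^{\pm2}f\|_{\bL^2}$ and $\langle f,g\rangle=\Re\int f\bar g$. The spaces with norms $\|\cdot\|_\pm$ are $\bL^2_\pm$. In a mixed norm $\bL^p\bL^q$ the first exponent refers to time. The Fourier transform in time is $\hat f(\omega)=\int e^{i\omega t}f(t)\,dt$. We put $\sigma_3=\operatorname{diag}(1,-1)$ and $\zeta=\xi+iy$. Unless otherwise stated, constants may depend on $V$, $K$, $\lambda_0$ and on a parameter $L$ introduced in Section \ref{S3}. The symbol $o(\cdot)$ refers to $\ep\to0$ with these quantities fixed, uniformly under \eqref{data}.

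\section{Basic notions.}\label{S2}

\subsection{Linear Schr\"odinger equation.}

Let $P_d$ be the projection onto the span of $\phi_1,\phi_2$, and $P_c=1-P_d$. For real $\omega=\kappa^2/2$, with $\kappa\ge0$ or $\kappa\in i\R_+$, the operator $\mathcal G(\omega)=(H-\omega-i0)^{-1}P_c$ has the kernel (see \cite{DT})
\begin{equation}\label{ker}
\mathcal G(\omega;x,x')=\frac{iT(\kappa)}{\kappa}f_+(\max(x,x'),\kappa)f_-(\min(x,x'),\kappa)-\sum_{j=1,2}\frac{\phi_j(x)\phi_j(x')}{e_j-\omega}.
\end{equation}
The poles at $e_j$ cancel, and $T(\kappa)/\kappa$ is bounded near zero because $V$ is generic. Outside $[-R,R]$ the functions $f_\pm$ are combinations of $e^{\pm i\kappa x}$. Let $\mathcal I=[\omega_*/2,2\omega_*]$. For $j=0,1$ we obtain
\begin{gather}
|\partial_x^j\mathcal G(\omega;x,x')|\lesssim\langle x\rangle\langle x'\rangle\quad(\omega\in\R),\qquad
|\partial_x^j\mathcal G(\omega;x,x')|\lesssim1\quad(\omega\in\mathcal I),\label{G1}\\
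\|\partial_x^j\mathcal G(\cdot)f(x)\|_{\bL^2(\R)}\lesssim\langle x\rangle\|f\|_{\bH^j},\qquad
\|\partial_x^j\mathcal G(\cdot)f(x)\|_{\bL^2(\mathcal I)}\lesssim\|f\|_{\bL^2}.\label{G2}
\end{gather}
The second bound in \eqref{G2} follows from \eqref{ker} and Plancherel's theorem, after splitting the $x'$ integral at $x$ and $\pm R$. For the first, note that $\mathcal G(\omega)f$ is the Fourier transform of $i\mathbf 1_{t>0}e^{-itH}P_cf$. Expand this function in the generalized eigenfunctions $Tf_\pm$, which satisfy $|Tf_\pm|\lesssim\min(1,\kappa\langle x\rangle)$ and $|T\partial_xf_\pm|\lesssim\kappa$, and apply Plancherel's theorem in $t$.

For generic potentials the kernel of the propagator satisfies (\cite{Wed,EKMT})
\begin{equation}\label{disp}
|e^{-itH}P_c(x,x')|\lesssim\min\left(|t|^{-1/2},\ \langle x\rangle\langle x'\rangle|t|^{-3/2}\right).
\end{equation}
The first of these bounds gives the Strichartz estimate in $\bL^4\bL^\infty$. Combine it with \eqref{G1}, \eqref{G2}, duality and the Christ--Kiselev lemma \cite{CK}, as in \cite{Miz}. It follows that the solution of $i\partial_tg=Hg+P_c(F_1+F_2)$ with initial value $P_cf$ obeys
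\begin{equation}\label{str}
\|g\|_{\bL^2\bL^2_-}+\|g\|_{\bL^4\bL^\infty}\lesssim\|f\|_{\bL^2}+\|F_1\|_{\bL^2\bL^2_+}+\|F_2\|_{\bL^1\bL^2}
\end{equation}
on any time interval. When $f=0$ the initial time may be $-\infty$.

Let $W(\omega,x)=\mathcal G(\omega)G(x)$. By \eqref{ker}, for $\omega\in\mathcal I$ and $\pm x>0$,
\begin{equation}\label{W}
W(\omega,x)=c_\pm(\omega)e^{i\sqrt{2\omega}\,|x|}+W^\flat(\omega,x),\qquad|\partial_\omega^l\partial_x^jW^\flat|\lesssim e^{-c|x|}\quad(l,j\le1),
\end{equation}
where $c_\pm(\omega)$ is smooth and $c_\pm(\omega_*)=c_\pm$. Together with \eqref{G1} this gives, for $\omega'$ near $\omega_*$ and all $\omega\in\R$,
\begin{equation}\label{Wlip}
|\partial_x^jW(\omega,x)-\partial_x^jW(\omega',x)|\lesssim\langle x\rangle\min(1,|\omega-\omega'|),\qquad j=0,1.
\end{equation}
Since $(H-\omega_*)W(\omega_*)=P_cG$, an integration by parts yields
\begin{equation}\label{Gamma}
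\Gamma:=2\Im\int W(\omega_*,x)G(x)\,dx=k\left(|c_+|^2+|c_-|^2\right).
\end{equation}

\subsection{Zakharov--Shabat system.}

For $q\in\bL^2$ and $y>0$ put
\[
q_y^*(x)=\int_x^\infty e^{-2y(s-x)}|q(s)|\,ds,\qquad\text{so that}\quad\|q_y^*\|_{\bL^2}\le\frac{\|q\|_{\bL^2}}{2y}.
\]
The following facts are classical. We include the short proofs because $q$ is not assumed integrable.

\begin{lemma}\label{Lzs}
Let $q\in\bL^2$ and $\zeta\in\C_+$.

(i) If $e^{i\zeta x}n(x)$ solves \eqref{zs}, then $|n|$ is nondecreasing. There is a unique solution $e^{i\zeta x}m(x,\zeta)$ with $m\to(0,1)$ as $x\to+\infty$, and every $n$ that is bounded near $+\infty$ is a multiple of $m$. The Jost function $m$ is holomorphic in $\zeta$, and
\[
0<|m|\le1,\qquad|m_1|\le q_y^*,\qquad|m_2(x)-1|\le\frac{\|q\|^2_{\bL^2(x,\infty)}}{2y},\qquad|m-(0,1)|\le2\|q\|_{\bL^1}.
\]

(ii) If $q$ is supported in $[x_-,x_+]$ and $m_2(x_-,\zeta)=0$, then $\zeta$ is an eigenvalue of $q$ and $y\le\|q\|_{\bL^\infty}$.

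(iii) Let $a$ be holomorphic in $\C_+$, with $|a|\le1$ and $|a-1|\le M/(2y)$. There is a positive measure $\nu$ of mass at most $M$, carried by $\R$ and the zeros of $a$, such that
\[
-\log|a(\zeta)|\le\int\frac{d\nu(\zeta')}{2|\zeta-\zeta'|}.
\]
\end{lemma}

\begin{proof}
(i) We have $\partial_x|n|^2=4y|n_1|^2$. The equations
\[
m_1(x)=-\int_x^\infty e^{2i\zeta(s-x)}q\,m_2\,ds,\qquad m_2(x)=1+\int_x^\infty\bar q\,m_1\,ds
\]
are solved by contraction near $+\infty$, and the solution is continued by \eqref{zs}. Monotonicity gives $|m|\le1$, and the other bounds follow from the equations. If $n$ is bounded near $+\infty$, the constant $e^{2i\zeta x}\det(n,m)$ tends to zero there, so it vanishes.

(ii) The solution $\psi=e^{i\zeta x}m$ decays exponentially at both ends. The bound for $y$ follows by integrating
\[
\partial_x(|\psi_1|^2-|\psi_2|^2)=2y|\psi|^2+4\Re(q\bar\psi_1\psi_2).
\]

(iii) By the canonical factorization (\cite[Chapter II]{Gar}),
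\[
-\log|a(\zeta)|=\sum_j\log\Big|\frac{\zeta-\bar\zeta_j}{\zeta-\zeta_j}\Big|+\int_\R\frac{y\,d\nu(s)}{2|\zeta-s|^2}+cy,
\]
where $\zeta_j$ are the zeros, $\nu\ge0$ and $c\ge0$. Assign the mass $4\Im\zeta_j$ to $\zeta_j$. Multiplying by $2y$ and letting $\zeta=iy\to i\infty$, we see that $c=0$ and that the total mass is at most $M$. Each term of the sum is at most $2\Im\zeta_j/|\zeta-\zeta_j|$.
\end{proof}

\section{Proof of Theorem \ref{T}.}\label{S3}

The reflection $x\to-x$ exchanges the two signs and replaces an eigenvalue $\zeta$ by $-\bar\zeta$. So we consider the sign $+$ and write $\alpha=\alpha_+$. By the conservation laws and the Gagliardo--Nirenberg inequality, $\|u(t)\|_{\bH^1}\lesssim\ep$ for all $t$. Let $m(t,x,\zeta)$ be the Jost function of $u(t)$.

The argument rests on three lemmas. The first is proved in Section \ref{S6}.

\begin{lemma}\label{L1}
Let $u\in\mathbf C([0,\infty);\bH^1)$ solve \eqref{nls}, with $\|u(t)\|_{\bL^2}\le1$ and $\|u(t)\|_{\bL^\infty}\le1$. For almost every $x>R$ and all $\zeta\in\C_+$, the function $\psi=e^{i(\zeta x+\zeta^2t)}m$ satisfies
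\begin{equation}\label{lax}
\partial_t\psi=\mathbf B\psi,\qquad
\mathbf B=\begin{pmatrix}-i\zeta^2+\frac i2|u|^2&\zeta u+\frac i2\partial_xu\\[2pt]-\zeta\bar u+\frac i2\partial_x\bar u&i\zeta^2-\frac i2|u|^2\end{pmatrix}.
\end{equation}
Moreover, for each $\kappa_0>0$ there is a constant $C$, depending only on $\kappa_0$, with the following property. If $0\le t<t'$, $x,x'>R$, $w=(x'-x)/(t'-t)$ and $0<y\le1$, then
\begin{align}
|m(t',x',\zeta)|&\le C|m(t,x,\zeta)|&&\text{when }w\le-2\xi-\kappa_0,\label{mon1}\\
|m(t,x,\zeta)|&\le C|m(t',x',\zeta)|&&\text{when }w\ge-2\xi+\kappa_0.\label{mon2}
\end{align}
\end{lemma}

The second lemma, proved in Sections \ref{S4} and \ref{S5}, describes the emitted wave. Fix $L\ge1$ and put
\[
\mu=\ep\delta^2,\qquad t_L=L(\ep\delta)^{-2}.
\]

\begin{lemma}\label{L2}
Assume \eqref{data} with $\ep$ small. Then, with $C_0$ independent of $L$,
\begin{equation}\label{outmass}
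\limsup_{t\to\infty}\|u(t)\|^2_{\bL^2(x>kt/4)}\le C_0\delta^2.
\end{equation}
There are $\mathbf C^1$ functions $S:[0,t_L]\to\C$ and $\varpi:[0,t_L]\to\R$, with
\[
|S(t)|\lesssim\mu,\qquad|S(0)|=\mu(1+o(1)),\qquad\omega_0:=\varpi(0)=\omega_*+O(\ep^2),
\]
such that the following holds. The value $\omega_0$ does not depend on $L$.

(i) $\int_J|\dot S+i\varpi S|\,dt=o(\mu)$, uniformly over intervals $J\subset[0,t_L]$ with $|J|\le1/\mu$.

(ii) With $n(t)=\Gamma\int_0^t|S|^2$, we have $\varpi(t)-\omega_0=d\,n(t)+o(\mu+n(t))$, uniformly on $[0,t_L]$.

(iii) For almost every $x_0\in[\log^2\delta,2\log^2\delta]$ and $j=0,1$,
\[
\partial_x^ju(t,x_0)=\partial_x^jW(\omega_0,x_0)S(t)+e^{-i\omega_0t}\left(r_j(t)+\dot p_j(t)\right),\qquad0\le t\le t_L,
\]
where $\|r_j\|_{\bL^2}=o(\mu^{1/2})$, and $p=(p_0,p_1)$ satisfies $\|p\|_{\bL^\infty}+\|\dot p\|_{\bL^2}+\|p\|_{\bL^2}\|\dot p\|_{\bL^2}=o(1)$.
\end{lemma}

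The third lemma is proved in Section \ref{S7}. We denote by $D_p$ the parabolic cylinder function.

\begin{lemma}\label{L3}
For $\alpha>0$,
\[
\mathcal Z(\alpha)=\left\{\lambda\in\C_+:D_{i/\alpha}\big(2e^{-i\pi/4}\lambda/\sqrt\alpha\big)=0\right\},\qquad\mathcal Z(-\alpha)=-\overline{\mathcal Z(\alpha)}.
\]
This set is finite, and it has at least $n$ points if $\alpha\le3/(4n-2)$.
\end{lemma}

Fix a point $x_0$ at which both \eqref{lax} and Lemma \ref{L2}(iii) hold. Put $k_0=\sqrt{2\omega_0}$ and $\beta=k|c_+||S(0)|$. For bounded $\lambda$, define $\zeta(\lambda)$ near $-k/2$ by $\zeta^2=\omega_0/2-\beta\lambda$. Then
\begin{equation}\label{zeta}
\zeta(\lambda)=-k_0/2+|c_+|\mu\,(\lambda+o(1)).
\end{equation}
We first show that the Jost function becomes very small near $\zeta(\lambda_0)$.

\begin{lemma}\label{L4}
There is $c_0>0$, independent of $L$, such that for small $\ep$
\[
|m(t_L,x_0,\zeta(\lambda_1))|\le e^{-c_0L/\ep}\qquad\text{for some }\lambda_1=\lambda_0+o(1).
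\]
\end{lemma}

\begin{proof}
It suffices to prove the claim along a subsequence of an arbitrary sequence of data with $\ep\to0$. Let $c_1=\frac14\Im\lambda_0$, and let $\lambda$ range over the closed disc $\Lambda$ with center $\lambda_0$ and radius $2c_1$. We use the time $\tau=\beta t\in[0,\beta t_L]$ and the norm $[F]=\sup_\tau\int_\tau^{\tau+1}|F|$. A prime denotes $d/d\tau$.

We will use twice the following observation. If $\chi'=(\mathbf M+\mathbf P')\chi$ and $\mathbf P$ is small, then $\tilde\chi=(1+\mathbf P)^{-1}\chi$ satisfies
\begin{equation}\label{gauge}
\tilde\chi'=(\mathbf M+\mathbf E)\tilde\chi,\qquad|\mathbf E|\le C|\mathbf P|\left(|\mathbf M|+|\mathbf P'|\right).
\end{equation}

\emph{Step 1: the rescaled system.} Set
\[
b(\tau)=\frac{e^{i\omega_0t}S(t)}{S(0)},\qquad\mathbf J(b)=\begin{pmatrix}0&b\\-\bar b&0\end{pmatrix},\qquad
\chi=e^{i(\omega_0t+\vartheta)\sigma_3/2}e^{i\vartheta/2+i\zeta^2t}m(t,x_0,\zeta),
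\]
with $\zeta=\zeta(\lambda)$ and a real constant $\vartheta$. By \eqref{W}, at $(\omega_0,x_0)$ we have
\[
\zeta W+\tfrac i2\partial_xW=-kc_+e^{ik_0x_0}+o(1),\qquad-\zeta\bar W+\tfrac i2\partial_x\bar W=k\bar c_+e^{-ik_0x_0}+o(1).
\]
Insert Lemma \ref{L2}(iii) into \eqref{lax}. The integrals of $|r_j|$ and of $|u(\cdot,x_0)|^2$ over a time interval of length $1/\beta$ are $o(1)$. The terms containing $\dot p$ form the derivative of an off-diagonal matrix $\mathbf P$, and we remove them by \eqref{gauge}. For a suitable $\vartheta$ we arrive at
\begin{equation}\label{sys}
\tilde\chi'=\left(i\lambda\sigma_3+\mathbf J(b)+\mathbf E\right)\tilde\chi,\qquad[\mathbf E]=o(1),\qquad\tilde\chi(0)=(0,1)+o(1),
\end{equation}
uniformly and holomorphically in $\lambda$. The initial value comes from Lemma \ref{Lzs}(i) and $\|u_0\|_{\bL^1}\lesssim\ep$. We extend $b$ and $\mathbf E$ by zero for $\tau>\beta t_L$.

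\emph{Step 2: the coefficient $b$.} Let $B(\tau)=\int_0^\tau|b|^2$. Note that $d\,\Gamma/(k|c_+|)^2=\alpha$ by \eqref{Gamma}. On $[0,\beta t_L]$, parts (i) and (ii) of Lemma \ref{L2} give
\[
|b|\lesssim1,\qquad b(0)=1,\qquad[b'+i\Theta b]=o(1),\qquad\Theta=\alpha B+o(1+B),
\]
where $\Theta=(\varpi-\omega_0)/\beta$ is real. Hence $|b|\to1$, and then $b\to e^{-i\alpha\tau^2/2}$, locally uniformly.

Let $\tau_0$ be large and fixed. For small $\ep$ we have $B(\tau)\ge\tau_0/2$ whenever $\tau\ge\tau_0$. On $[\tau,\tau+1]\cap[0,\beta t_L]$ we write
\[
\alpha B(\tau)\,b=ib'-i(b'+i\Theta b)+(\alpha B(\tau)-\Theta)b.
\]
Integration gives
\[
\Big|\int_\tau^{\tau+s}b\Big|\le\frac C{\tau_0}+o(1)\qquad\text{for }\tau\ge\tau_0,\ 0\le s\le1.
\]
Therefore $b=b_1+b_2'$, where both $b_1=\int_\tau^{\tau+1}b$ and $b_2=-\int_0^1\big(\int_\tau^{\tau+s}b\big)ds$ obey this bound. We apply \eqref{gauge} with $\mathbf P=\mathbf J(b_2)$. On $[\tau_0,\infty)$ the system \eqref{sys} becomes $\varphi'=(i\lambda\sigma_3+\mathbf E_1)\varphi$, with $[\mathbf E_1]\le C/\tau_0+o(1)$.

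\emph{Step 3: the decaying solution.} Since $\Im\lambda\ge2c_1$, for $\tau_0$ large enough the equations
\[
\varphi_1(\tau)=e^{i\lambda(\tau-\tau_0)}+\int_{\tau_0}^\tau e^{i\lambda(\tau-s)}(\mathbf E_1\varphi)_1\,ds,\qquad
\varphi_2(\tau)=-\int_\tau^\infty e^{i\lambda(s-\tau)}(\mathbf E_1\varphi)_2\,ds
\]
are solved by contraction in the norm $\sup e^{c_1(\tau-\tau_0)}|\varphi|$, and $\varphi(\tau_0)$ is close to $(1,0)$. We return to \eqref{sys} and continue this solution to $\tau=0$. This gives a solution $\chi^s(\tau,\lambda)$ of the differential equation in \eqref{sys}, holomorphic in $\lambda$, with
\[
|\chi^s(\tau)|\le Ce^{-c_1\tau},\qquad|\chi^s(0)|\ge1/C.
\]
By Montel's theorem and Gronwall's inequality, along a subsequence $\chi^s$ converges to a nonzero solution $\chi^\infty$ of \eqref{model} that tends to zero at infinity. Such a solution is unique up to a factor, because \eqref{model} has trace zero. So the zeros of $\chi_1^\infty(0,\lambda)$ inside $\Lambda$ are exactly the points of $\mathcal Z(\alpha)$, and they are isolated by Lemma \ref{L3}.

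Now $\det(\chi^s(0,\lambda),\tilde\chi(0,\lambda))\to\chi_1^\infty(0,\lambda)$. By Hurwitz's theorem the determinant vanishes at some $\lambda_1\to\lambda_0$. At this point $\tilde\chi$ is a bounded multiple of $\chi^s$. Since $|e^{i\zeta^2t}|\ge1$, we get $|m(t_L,x_0,\zeta(\lambda_1))|\le Ce^{-c_1\beta t_L}$. Finally, $\beta t_L=(k|c_+|+o(1))L/\ep$, so we may take $c_0=c_1k|c_+|/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
Let $\zeta_1=\zeta(\lambda_1)$ and $y_1=\Im\zeta_1$, so that $y_1$ is comparable to $\mu$. The solution is now fixed, and we let the time tend to infinity.

Take $t_n\to\infty$. Since $u(t_n)^*_{y_1/2}$ is bounded in $\bL^2$, there are points $x_n\in[kt_n/4,kt_n/2]$ at which it tends to zero. Then $m_1(t_n,x_n,\zeta)\to0$ for $\Im\zeta\ge y_1/2$. Along a subsequence, $m_2(t_n,x_n,\cdot)$ converges locally uniformly in $\C_+$ to a function $a$. By Lemma \ref{Lzs}(i) and \eqref{outmass}, $a$ satisfies the hypotheses of Lemma \ref{Lzs}(iii) with $M=C_0\delta^2$.

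We apply \eqref{mon1} between $(t_L,x_0)$ and $(t_n,x_n)$, with $\kappa_0=k/4$. Lemma \ref{L4} gives $|a(\zeta_1)|\le Ce^{-c_0L/\ep}$. Let $r$ be the distance from $\zeta_1$ to the union of $\R$ and the zeros of $a$. For small $\ep$, Lemma \ref{Lzs}(iii) gives
\[
\frac{c_0L}{2\ep}\le\frac{C_0\delta^2}{2r},\qquad\text{that is,}\quad r\le\frac{C_0\mu}{c_0L}.
\]
If $L$ is large, then $r<y_1/2$. Hence $a$ has a zero $\zeta_*$ with $|\zeta_*-\zeta_1|\le C_0\mu/(c_0L)$, and
\begin{equation}\label{zero}
m(t_n,x_n,\zeta_*)\to0.
\end{equation}
Write $\zeta_*=(-v+iA)/2$. As $L$ is arbitrary, \eqref{zeta} and a diagonal argument give \eqref{par}.

It remains to locate the eigenvalue for all large $t$. Let $0<\gamma<v$ and $x_\pm=(v\pm\gamma)t$. By \eqref{mon1}, for each $n$,
\[
\limsup_{t\to\infty}|m(t,x_-,\zeta_*)|\le C_\gamma|m(t_n,x_n,\zeta_*)|.
\]
So $m(t,x_-,\zeta_*)\to0$ by \eqref{zero}. Next choose $x'=x'(t)\in[(v+\gamma/2)t,x_+]$ with $u(t)^*_{A/2}(x')\to0$. By \eqref{mon2}, applied from the point $(0,R+1)$, the quantity $|m(t,x',\zeta_*)|$ is bounded below for large $t$.

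Let $\tilde m$ be the Jost function of $u(t)\mathbf 1_{[x_-,x_+]}$. At $(x',\zeta_*)$ the first components of $m$ and $\tilde m$ tend to zero. Hence the combination
\[
\tilde m-\frac{\tilde m_2(x')}{m_2(x')}\,m
\]
has a bounded coefficient and tends to zero at $x'$. On $[x_-,x']$ its modulus is nondecreasing, by Lemma \ref{Lzs}(i), so it also tends to zero at $x_-$. Thus $\tilde m_2(x_-,\zeta_*)\to0$.

By Lemma \ref{Lzs}(iii), the function $\tilde m_2(x_-,\cdot)$ has a zero that tends to $\zeta_*$. By Lemma \ref{Lzs}(ii), this zero is an eigenvalue and \eqref{nodecay} holds. The last assertion of the theorem is contained in Lemma \ref{L3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
In case (a), $h=s(\varphi-\phi_1\int\varphi\phi_1)+O(|s|^3)$ in $\Sigma$. In case (b), $h=s\varphi$. In both cases \eqref{data} holds with $K$ depending only on $V$ and $\varphi$, and $\mathcal Z(\alpha_\pm)\neq\emptyset$. The lower bound in $\bL^p$ follows from \eqref{nodecay}, the $\bH^1$ bound and the Gagliardo--Nirenberg inequality.
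\end{proof}

\section{Equations for the discrete modes.}\label{S4}

We use a low order version of the refined profiles of Cuccagna and Maeda \cite{CM1,CM2}. It has to be exact to first order in $z_2$, because $\delta$ may be arbitrarily small compared with $\ep$. For $z=(z_1,z_2)\in\C^2$ put
\[
I_j=|z_j|^2,\qquad S=z_2^2\bar z_1,\qquad a_{jl}=\int\phi_j^2\phi_l^2,\qquad N(u)=Hu-|u|^2u.
\]
Let $\mathcal E^j=\{f:e^{c\langle x\rangle}f\in\bH^j\}$ with a small $c>0$. A smooth function is $O(|z|^a|z_2|^b)$ exactly when it vanishes to order $a+b$ at the origin and to order $b$ on $\{z_2=0\}$. Such estimates can therefore be differentiated. Primes denote real differentials.

The implicit function theorem gives real $q,q_1,q_2\in\mathcal E^2$ and real $\Omega_1,\Omega_2$, smooth in a small parameter $I$, such that $\int q\phi_1=\int q_1\phi_2=1$ and
\begin{gather*}
(H-\Omega_1)q=Iq^3,\qquad(H-\Omega_2)q_1=2Iq^2q_1+I^2q^2q_2,\\
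(H-2\Omega_1+\Omega_2)q_2=2Iq^2q_2+q^2q_1.
\end{gather*}
Here we used that $2e_1-e_2$ lies below the spectrum. At $I=0$ we have $q=\phi_1$ and $q_1=\phi_2$. Pairing the first two equations with $\phi_1$ and $\phi_2$, we find
\[
\Omega_1=e_1-a_{11}I+O(I^2),\qquad\Omega_2=e_2-2a_{12}I+O(I^2).
\]
The ground state is $Q(z_1)=z_1q(I_1)$. We define
\[
\omega_1=\Omega_1(I_1)-2a_{12}I_2,\qquad\omega_2=\Omega_2(I_1)-a_{22}I_2,\qquad\varpi=2\omega_2-\omega_1.
\]

\begin{lemma}\label{Lprof}
Near $0\in\C^2$ there are a smooth map $\Phi$ into $\mathcal E^2$ and a smooth vector field $X$, both commuting with multiplication by $e^{i\theta}$, such that $\Phi(z_1,0)=Q(z_1)$, $\Phi(z)=z_1\phi_1+z_2\phi_2+O(|z|^3)$, and
\begin{equation}\label{X}
X_1=-i\omega_1z_1+O(|z|^3|z_2|^2),\qquad X_2=-i\omega_2z_2+O(|z|^2|z_2|^3).
\end{equation}
The remainder $\mathcal R=N(\Phi)-i\Phi'X$ satisfies
\begin{equation}\label{R}
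\mathcal R=-SP_cG+O(|z|^3|z_2|^2)\ \text{ in }\mathcal E^0,\qquad\langle\mathcal R,\Phi'w\rangle=0\ \text{ for all }w\in\C^2.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\psi_1,\psi_2,\psi_3\in\mathcal E^2$ with
\[
(H-e_1)\psi_1=2G-2a_{12}\phi_1,\qquad(H-e_2)\psi_2=\phi_2^3-a_{22}\phi_2,\qquad(H-\omega_*)\psi_3=P_dG,
\]
and set
\[
\Phi=z_1q(I_1)+z_2q_1(I_1)+z_1^2\bar z_2q_2(I_1)+I_2z_1\psi_1+I_2z_2\psi_2+S\psi_3.
\]
For the field $(-i\omega_1z_1,-i\omega_2z_2)$, the terms of order zero and one in $z_2$ cancel exactly in the remainder. The only cubic term left is $-SP_cG$. So the first relation in \eqref{R} holds for this field.

The form $\langle i\Phi'\cdot,\Phi'\cdot\rangle$ is nondegenerate. Hence there is a unique correction $F$ of the field for which the second relation holds. Since $P_c\Phi'=O(|z|^2)$, we have $F=O(|z|^3|z_2|^2)$, and the first relation is preserved.

It remains to remove from $F_2$ its quadratic part in $z_2$. This part is $F^{(2)}+F^{(0)}+F^{(-2)}$, where the three terms are multiples of $z_2^2$, $|z_2|^2$ and $\bar z_2^2$, with coefficients $O(|z_1|^3)$ depending on $z_1$. By gauge covariance, along the uncorrected field $F^{(j)}$ oscillates with frequency $\omega_2+(j-1)(\omega_2-\omega_1)$. We replace $z_2$ by the new coordinate
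\[
z_2+\sum_{j=0,\pm2}\frac{F^{(j)}}{i(j-1)(\Omega_2-\Omega_1)(I_1)}.
\]
This gives \eqref{X}. The change of coordinates is $O(|z|^3|z_2|^2)$, so the other assertions are unaffected.
\end{proof}

Let $M(u)=\|u\|_{\bL^2}^2$ and $E(u)=\langle Hu,u\rangle-\frac12\|u\|_{\bL^4}^4$. With $X^0=-iz$, gauge covariance and \eqref{R} give
\begin{equation}\label{ham}
(M\circ\Phi)'w=2\langle i\Phi'X^0,\Phi'w\rangle,\qquad(E\circ\Phi)'w=2\langle i\Phi'X,\Phi'w\rangle.
\end{equation}
By antisymmetry and the gauge invariance of $E$, both $M\circ\Phi$ and $E\circ\Phi$ are constant along $X$. Consequently they contain no term linear in $z_2$, since such a term would oscillate with frequency $\Omega_2-\Omega_1\ne0$. Thus
\begin{equation}\label{ME}
M(\Phi)=M_0(I_1)+I_2+O(|z|^2I_2),\qquad E(\Phi)=E_0(I_1)+e_2I_2+O(|z|^2I_2),
\end{equation}
where $M_0'=1+O(I_1)$ and $E_0'=\Omega_1M_0'$.

By the implicit function theorem, every small $u$ has a unique small decomposition
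\begin{equation}\label{dec}
u=\Phi(z)+\eta,\qquad\langle i\eta,\Phi'(z)w\rangle=0\quad\text{for all }w\in\C^2.
\end{equation}
The differential of $u\mapsto z$ differs from $f\mapsto(\int f\phi_1,\int f\phi_2)$ by $O(\|u\|_{\bL^2}^2)$. Comparing $u_0$ with $Q(\int u_0\phi_1)$, we get
\begin{equation}\label{init}
|z_1(0)|=\ep(1+O(\ep^2)),\qquad|z_2(0)|=\delta(1+O(\ep^2)),\qquad\|\eta(0)\|_\Sigma\lesssim\delta.
\end{equation}
For the solution, $z(t)$ is of class $\mathbf C^1$, and $|z|+\|\eta\|_{\bH^1}\lesssim\ep$. The orthogonality condition gives
\begin{equation}\label{Pd}
\|P_d\eta\|_{\mathcal E^2}\lesssim\ep^2\|\eta\|_-.
\end{equation}
From now on $S$ and $\varpi$ are evaluated along $z(t)$. They are the functions of Lemma \ref{L2}. Put $Y=\dot z-X(z)$.

\begin{lemma}\label{Lmod}
For all $t\ge0$, with constants independent of $L$,
\begin{gather}
I_2+\|\eta\|_{\bH^1}^2+|I_1-I_1(0)|\lesssim\delta^2,\label{orb}\\
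|Y|\lesssim\ep\delta\|\eta\|_-,\qquad|\dot S+i\varpi S|\lesssim\ep\mu\left(\mu+\|\eta\|_-\right),\label{Y}\\
\frac d{dt}\big(M(\Phi),E(\Phi)\big)=-2\langle P_c\eta,iSG\rangle\,(1,\omega_*)+O\left(\ep^2\mu\|\eta\|_-+\ep^2\|\eta\|_-^2\right).\label{bal}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{dec}, $M(u)=M(\Phi)+M(\eta)$ and
\[
E(u)=E(\Phi)+2\langle\mathcal R,\eta\rangle+\langle H\eta,\eta\rangle+O(\ep^2\|\eta\|_{\bH^1}^2).
\]
Conservation of $M$ and \eqref{ME} give $|I_1-I_1(0)|\lesssim\delta^2+I_2+M(\eta)$. Next, $H-e_1$ is coercive on the range of $P_c$, and $e_2>e_1$. So conservation of $E-\Omega_1(I_1(0))M$, together with \eqref{ME} and \eqref{Pd}, gives
\[
I_2+\|\eta\|_{\bH^1}^2\lesssim\delta^2+|I_1-I_1(0)|^2.
\]
Since $|I_1-I_1(0)|\lesssim\ep^2$, these two inequalities imply \eqref{orb}.

The equation for $\eta$ is
\begin{equation}\label{eta}
i\partial_t\eta+i\Phi'Y=N(\Phi+\eta)-N(\Phi)+\mathcal R.
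\end{equation}
Write $N(\Phi+\eta)-N(\Phi)=N'(\Phi)\eta+\mathcal Q$, where $|\mathcal Q|\lesssim\ep|\eta|^2$. Pair \eqref{eta} with $\Phi'w$ for a constant $w$. We use the time derivative of \eqref{dec}, the symmetry of $N'(\Phi)$, and the identity
\[
N'(\Phi)\Phi'w=i\Phi''(X,w)+i\Phi'X'w+\mathcal R'w.
\]
The result is
\begin{equation}\label{modeq}
\langle i\Phi'Y,\Phi'w\rangle=\langle i\eta,\Phi''(Y,w)\rangle+\langle\eta,\mathcal R'w\rangle+\langle\mathcal Q,\Phi'w\rangle.
\end{equation}
As $\mathcal R'=O(\ep\delta)$ and $\|\eta\|_-\lesssim\delta$, this gives the bound for $Y$. By \eqref{X}, $|\dot S+i\varpi S|\lesssim\ep^3\delta^4+\ep\delta|Y|$, which completes \eqref{Y}.

By \eqref{ham}, the left side of \eqref{bal} equals
\[
-2\left(\langle i\Phi'Y,\Phi'X^0\rangle,\ \langle i\Phi'Y,\Phi'X\rangle\right).
\]
By \eqref{R}, $\mathcal R'X^0=iSP_cG+O(\ep^2\mu)$ and $\mathcal R'X=i\omega_*SP_cG+O(\ep^2\mu)$. Since $|X^0|+|X|\lesssim\ep$, \eqref{bal} follows from \eqref{modeq}.
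\end{proof}

\section{Estimates for the radiation.}\label{S5}

Here we prove Lemma \ref{L2}. The bound \eqref{outmass} and the stated sizes of $S$ and $\omega_0$ follow from \eqref{init} and \eqref{orb}.

By \eqref{eta}, the function $g=P_c\eta$ satisfies
\[
i\partial_tg=Hg+P_c(-SG+F_1+F_2),\qquad F_2=-|g|^2g.
\]
Every term of $F_1$ has an exponentially decaying factor. From \eqref{R}, \eqref{Pd}, \eqref{orb} and \eqref{Y} we get $\|\eta\|_-\lesssim\|g\|_-$ and
\begin{equation}\label{F}
\|F_1\|_+\lesssim\ep^2\left(\mu+\|g\|_-\right),\qquad\|F_2\|_{\bH^1}\lesssim\delta\|g\|_{\bL^\infty}^2.
\end{equation}
Let $t'\le t_L$. On $[0,t']$ we write $g=g_0+g_1+g_2$. Here $g_0=e^{-itH}g(0)$, while $g_1$ and $g_2$ are the Duhamel integrals of $-SG$ and of $F_1+F_2$. We extend $S,F_1,F_2$ by zero outside $[0,t']$. The functions $g_j$ are then defined for all $t\geq0$, and we set them to zero for $t<0$. Thus
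\begin{equation}\label{ft}
\hat g_0=-i\mathcal G(\omega)g(0),\qquad\hat g_1=\hat S(\omega)W(\omega),\qquad\hat g_2=-\mathcal G(\omega)(\hat F_1+\hat F_2).
\end{equation}
We put $\rho=\ep^{3/2}$. We will repeatedly use $\mu t_L^{1/2}\lesssim\delta\lesssim\ep$ and $\ep^{-4}\lesssim t_L\lesssim\delta^{-4}$.

\begin{lemma}\label{Lrad}
For small $\ep$ and $t'=t_L$, with time norms over $[0,t_L]$,
\begin{gather}
\|g\|_{\bL^2\bL^2_-}\lesssim\delta,\qquad\|g_2\|_{\bL^2\bL^2_-}+\|F_1\|_{\bL^2\bL^2_+}+\|F_2\|_{\bL^1\bH^1}\lesssim\ep\delta,\label{rad}\\
\|\min(1,|\omega-\omega_0|)\hat S\|_{\bL^2}\lesssim\mu.\label{Shat}
\end{gather}
\end{lemma}

\begin{proof}
We argue by continuity in $t'$. Assume that on $[0,t']$
\begin{equation}\label{boot}
\|g_2\|_{\bL^2\bL^2_-}+\|g_2\|_{\bL^4\bL^\infty}\le\ep^{1/2}\delta.
\end{equation}
Since $\|S\|_{\bL^2}\lesssim\delta$, \eqref{str} gives $\|g\|_{\bL^2\bL^2_-}\lesssim\delta$. By \eqref{orb}, $|\varpi-\omega_0|\lesssim\delta^2$. So \eqref{Y} gives $\|\dot S+i\omega_0S\|_{\bL^2(0,t')}\lesssim\delta^3$. After an integration by parts, $(\omega-\omega_0)\hat S$ is the sum of a function bounded by $C\mu$ and a function of $\bL^2$ norm $O(\delta^3)$. This proves \eqref{Shat}, and also
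\begin{equation}\label{far}
\|\hat S\|_{\bL^2(|\omega-\omega_0|\ge\rho)}\lesssim\mu\rho^{-1/2}+\delta^3\rho^{-1}\lesssim\ep^{1/2}\delta.
\end{equation}

We claim that on $[0,t']$
\begin{equation}\label{sup}
\|g\|_{\bL^2\bL^\infty}\lesssim\ep^{1/2}.
\end{equation}
By \eqref{disp} and Sobolev's inequality, $\|g_0(t)\|_{\bL^\infty}\lesssim\delta\langle t\rangle^{-1/2}$. So $g_0$ contributes $O(\delta|\log\delta|^{1/2})$. By \eqref{boot} and H\"older's inequality, $g_2$ contributes at most $t_L^{1/4}\ep^{1/2}\delta\lesssim\ep^{1/2}$.

To treat $g_1$, split $\hat S$ with the cutoff $\theta((\omega-\omega_0)/\rho)$, where $\theta\in C_0^\infty$ equals $1$ on $[-1,1]$. By \eqref{far} and \eqref{str}, the outer part is estimated like $g_2$. The inner part equals $\int_0^{t'}\mathcal K(t-s,x)S(s)\,ds$, where
\[
\mathcal K(s,x)=\frac1{2\pi}\int e^{-i\omega s}\,\theta\Big(\frac{\omega-\omega_0}\rho\Big)W(\omega,x)\,d\omega.
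\]
The term $W^\flat$ in \eqref{W} gives a kernel bounded in $\bL^1_s$. For the kernel $\mathcal K_0$ of the main term, Plancherel's theorem gives
\[
\|\mathcal K_0\|_{\bL^2_s}\lesssim\rho^{1/2},\qquad\|(s-|x|/k_0)\mathcal K_0\|_{\bL^2_s}\lesssim\rho^{-1/2}(1+\rho^2|x|).
\]
If $|x|\le2k_0t_L$, we use $\|f\|_{\bL^1}^2\lesssim\|f\|_{\bL^2}\|(s-s_0)f\|_{\bL^2}$ and get $\|\mathcal K_0\|_{\bL^1_s}\lesssim(1+\rho^2t_L)^{1/2}$. If $|x|>2k_0t_L$, the second bound alone gives
\[
\|\mathcal K_0\|_{\bL^1(|s|\le t_L)}\lesssim(\rho t_L)^{-1/2}+\rho^{3/2}t_L^{1/2}.
\]
Since $\rho^2t_L\gtrsim1$, both bounds are $O(\rho t_L^{1/2})$. Thus the inner part is pointwise $O(\mu\rho t_L^{1/2})$ on $[0,t']$, and its $\bL^2\bL^\infty$ norm is $O(\mu\rho t_L)=O(\ep^{1/2})$. This proves \eqref{sup}.

Now \eqref{F} gives $\|F_1\|_{\bL^2\bL^2_+}\lesssim\ep^2\delta$ and $\|F_2\|_{\bL^1\bH^1}\lesssim\ep\delta$. By \eqref{str}, the left side of \eqref{boot} is $O(\ep\delta)$. This closes the continuity argument.
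\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
(i) By \eqref{Y} and \eqref{rad}, the integral is at most $C\ep\mu(1+\delta\mu^{-1/2})\lesssim\ep^{1/2}\mu$.

(ii) We integrate \eqref{bal} over $[0,t]$. By \eqref{rad}, the error term contributes $O(\ep^2\delta^2)=O(\ep\mu)$. Interpolation in \eqref{disp} gives
\[
\Big|\int g_0(t)G\,dx\Big|\lesssim\langle t\rangle^{-7/8}\left(\|\langle x\rangle^{3/8}g(0)\|_{\bL^1}+\|g(0)\|_{\bL^2}\right)\lesssim\delta\langle t\rangle^{-7/8}.
\]
So $g_0$ contributes $O(\mu\delta t_L^{1/8})=O(\delta^{1/2}\mu)$.

By \eqref{ft}, \eqref{Wlip}, \eqref{Shat} and \eqref{rad},
\[
\|g_1+g_2-SW(\omega_*)\|_{\bL^2\bL^2_-}\lesssim\mu+\ep^2\delta+\ep\delta\lesssim\ep\delta.
\]
This difference therefore contributes $O(\ep\delta\,n(t)^{1/2})=O(\ep^{1/2}(\mu+n(t)))$. For the main term, $2\langle SW(\omega_*),iSG\rangle=\Gamma|S|^2$ by \eqref{Gamma}.

Let $\Delta I_j=I_j(t)-I_j(0)$. Using \eqref{ME} and \eqref{orb} we obtain, up to errors $o(\mu+n)$,
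\[
\Delta I_1+\Delta I_2=-n,\qquad e_1\Delta I_1+e_2\Delta I_2=-\omega_*n.
\]
Hence $\Delta I_1=n$ and $\Delta I_2=-2n$, up to errors of the same size. On the other hand,
\[
\varpi-\omega_0=(a_{11}-4a_{12})\Delta I_1+2(a_{12}-a_{22})\Delta I_2+O(\ep^2\delta^2).
\]
Since $d=a_{11}-8a_{12}+4a_{22}$, this proves (ii).

(iii) At $x_0$, the functions $\Phi(z)$ and $P_d\eta$ and their $x$ derivatives are smaller than any power of $\delta$. We include them in $r_j$. What remains is
\[
h_j(t)=\partial_x^j\big(g_0+g_1+g_2-SW(\omega_0)\big)(t,x_0),\qquad t\in\R.
\]
By \eqref{Wlip} and \eqref{Shat}, the part coming from $g_1-SW(\omega_0)$ has $\bL^2$ norm $O(x_0\mu)$. For $g_0$ and $g_2$ we use \eqref{ft}, \eqref{G1}, \eqref{G2}, \eqref{rad} and Minkowski's inequality. We get
\[
\|h_j\|_{\bL^2}\lesssim x_0\delta,\qquad
\|\hat h_j\|_{\bL^2(|\omega-\omega_0|\le\rho)}\lesssim\rho^{1/2}\|g(0)\|_{\bL^1}+\ep\delta+x_0\mu\lesssim\ep^{3/4}\delta=\ep^{1/4}\mu^{1/2}.
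\]
We put into $r_j$ the part of $e^{i\omega_0t}h_j$ with frequencies in $[-\rho,\rho]$. The rest is the derivative of a function $p_j\in\bH^1(\R)$, with $\|\dot p_j\|_{\bL^2}\lesssim x_0\delta$ and $\|p_j\|_{\bL^2}\lesssim x_0\delta/\rho$. Therefore
\[
\|p\|_{\bL^\infty}^2\lesssim\|p\|_{\bL^2}\|\dot p\|_{\bL^2}\lesssim x_0^2\delta^{1/2}=o(1).\qedhere
\]
\end{proof}

\section{Estimates for the Lax pair.}\label{S6}

This section contains the proof of Lemma \ref{L1}. We denote by $P=(t,x)$ the points of the quadrant $t\ge0$, $x>R$, and we put $\theta(P)=\zeta x+\zeta^2t$. The matrix $\mathbf A$ in \eqref{zs} is taken with $q=u$.

\begin{lemma}\label{Ltr}
There are matrices $\mathcal T(P',P)$ of determinant one, continuous in $P,P'$ and entire in $\zeta$, such that $\mathcal T(P'',P')\mathcal T(P',P)=\mathcal T(P'',P)$ and
\begin{equation}\label{transp}
\mathcal T(P',P)\,e^{i\theta(P)}m(P)=e^{i\theta(P')}m(P'),\qquad\zeta\in\C_+.
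\end{equation}
Equation \eqref{lax} holds for almost every $x>R$. If $P'-P=(s,ws)$ and $y\ge0$, then
\begin{equation}\label{crude}
\|\mathcal T(P',P)\|\le e^{(|w+2\xi|+1)y|s|}.
\end{equation}
\end{lemma}

\begin{proof}
For $x>R$, equation \eqref{nls} is equivalent to the relation
\[
\partial_t\mathbf A-\partial_x\mathbf B+\mathbf A\mathbf B-\mathbf B\mathbf A=0
\]
in the sense of distributions (\cite{ZS}). Let $\mathcal U(t;x,x')$ be the transfer matrix of \eqref{zs} from $x'$ to $x$. If we mollify $\mathbf A$ and $\mathbf B$ in $x$, the relation holds up to an error that tends to zero in $\bL^1_{\rm loc}$. We differentiate the mollified transfer matrix in $t$ and pass to the limit along a subsequence. For $x,x'$ in a set of full measure that depends only on $u$, this shows that $\mathcal U$ is absolutely continuous in $t$, with
\[
\partial_t\mathcal U=\mathbf B(t,x)\mathcal U-\mathcal U\mathbf B(t,x').
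\]
Fix such an $x'$, solve $\partial_t\Psi_0=\mathbf B(t,x')\Psi_0$ with $\Psi_0(0)=1$, and set $\Psi=\mathcal U\Psi_0$. Then $\Psi$ is continuous, it solves \eqref{zs}, and it solves \eqref{lax} for almost every $x$. Define $\mathcal T(P',P)=\Psi(P')\Psi(P)^{-1}$.

The Hermitian parts of $\mathbf A$ and $\mathbf B$ are $y\sigma_3$ and $2\xi y\sigma_3+iy\mathbf J(u)$. They are continuous, since they do not contain $\partial_xu$. Hence, for a constant vector $c$, the function $|\Psi c|^2$ is of class $\mathbf C^1$. Along a segment of velocity $w$ we have
\[
\Big|\frac d{dt}\log|\Psi c|\Big|\le y\sqrt{(w+2\xi)^2+|u|^2},
\]
which gives \eqref{crude}.

By \eqref{crude}, the function $\mathcal T((t,x),(0,x))m(0,x)$ is bounded in $x$. By Lemma \ref{Lzs}(i) it is a multiple of $m(t,x)$. Choose admissible $x_n\to\infty$ with $\int_0^t(|u|+|\partial_xu|)(s,x_n)\,ds\to0$. Then $\mathcal T((t,x_n),(0,x_n))\to e^{-i\zeta^2t\sigma_3}$, so the factor is $e^{i\zeta^2t}$. This proves \eqref{transp} and \eqref{lax}.
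\end{proof}

Note that $|e^{i\theta(P')-i\theta(P)}|=e^{-(w+2\xi)ys}$, and that $\|\mathcal T^{-1}\|=\|\mathcal T\|$ because $\det\mathcal T=1$. So \eqref{mon1} and \eqref{mon2} follow from \eqref{transp} and the next lemma, which removes the loss $e^{y|s|}$ from \eqref{crude}.

\begin{lemma}\label{Lkey}
If $P'-P=(s,ws)$, $|w+2\xi|\ge\kappa_0$ and $0<y\le1$, then
\[
\|\mathcal T(P',P)\|\le C(\kappa_0)\,e^{|w+2\xi|y|s|}.
\]
\end{lemma}

\begin{proof}
Fix $\xi_0$ with $|w+2\xi_0|\ge\kappa_0$, and let $\zeta$ range over the rectangle
\[
\Pi=\{|\xi-\xi_0|<\kappa_0/4,\ 0<y<2\}.
\]
On $\Pi$ the sign of $w+2\xi$ is constant, and $\kappa:=|w+2\xi|\ge\kappa_0/2$. Exchanging $P$ and $P'$ if necessary, we may assume that $|e^{i\theta}|$ increases from $P$ to $P'$. We have to bound the entire function
\[
\mathcal N(\zeta)=e^{i\theta(P)-i\theta(P')}\mathcal T(P',P).
\]

Divide the segment by points $P_0=P,\dots,P_n=P'$, whose time distances from $P$ are $s_0=0$ and
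\[
s_j=\min\left(|s|,(1+\kappa_0/2)^{j-1}\right),\qquad1\le j\le n.
\]
Here $n$ is the first index with $s_n=|s|$. Put $\ell_j=-\log|m(P_j,\zeta)|\ge0$ and $\rho_j=e^{\kappa ys_j-\ell_j}$. At $P_j$ use an orthonormal basis of determinant one whose first vector is a positive multiple of $e^{i\theta(P_j)}m(P_j)$. By \eqref{transp} and \eqref{crude}, in these bases
\[
\mathcal T(P_{j+1},P_j)=\begin{pmatrix}\rho_{j+1}/\rho_j&b_j\\0&\rho_j/\rho_{j+1}\end{pmatrix},\qquad|b_j|\le e^{(\kappa+1)y(s_{j+1}-s_j)}.
\]
The upper right entry of the product of these matrices is $\rho_0\rho_n\sum_jb_j/(\rho_j\rho_{j+1})$. We have $s_{j+1}-s_j\le1+\kappa s_j$. With $c=\kappa_0/4$ we deduce
\[
\|\mathcal N\|\le e^{\ell_0}+e^{\ell_n}+e^y\sum_{j<n}e^{\ell_j+\ell_{j+1}-2cys_j},
\]
and hence
\begin{equation}\label{log}
\log^+\|\mathcal N\|\le y+\log\Big(2+\sum_{j<n}e^{-cys_j}\Big)+\ell_0+\ell_n+\sum_{j<n}(\ell_j+\ell_{j+1}-cys_j)_+.
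\end{equation}

We claim that the right side is bounded in $\bL^1(\Pi)$ by a constant depending only on $\kappa_0$. The logarithm is at most $C+|\log y|$. Since $\ell_j\le-\log|m_2(P_j)|$, Lemma \ref{Lzs}(iii) with $M=1$ shows that the $\ell_j$ are uniformly bounded in $\bL^p(\Pi)$ for each $p<2$. For $j\ge1$ we use $(\ell-r)_+\le\ell^{9/8}r^{-1/8}$ and H\"older's inequality with exponents $3/2$ and $3$. This gives
\[
\int_\Pi(\ell_j+\ell_{j+1}-cys_j)_+\le Cs_j^{-1/8}\Big(\int_\Pi(\ell_j+\ell_{j+1})^{27/16}\Big)^{2/3}\Big(\int_\Pi y^{-3/8}\Big)^{1/3}\le Cs_j^{-1/8}.
\]
The numbers $s_j$ with $1\le j<n$ grow geometrically, so the claim follows.

By \eqref{crude}, $\log^+\|\mathcal N\|$ vanishes on the real axis. Extended by zero to $y<0$, it is a continuous nonnegative subharmonic function. Apply the mean value inequality on the disc with center $\xi_0+iy$ and radius $\min(1,\kappa_0/4)$. This gives $\log^+\|\mathcal N(\xi_0+iy)\|\le C(\kappa_0)$ for $0<y\le1$.
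\end{proof}

\section{The limiting spectral problem and the square well.}\label{S7}

\begin{proof}[Proof of Lemma \ref{L3}]
The relation between $\alpha$ and $-\alpha$ follows by complex conjugation. Let $\alpha>0$, and put
\[
\nu=1/\alpha,\qquad s=\sqrt\alpha\,\tau+2\lambda/\sqrt\alpha,\qquad w=e^{i\alpha\tau^2\sigma_3/4}\chi.
\]
Then \eqref{model} becomes
\begin{equation}\label{lz}
w_1'=\tfrac i2sw_1+\sqrt\nu\,w_2,\qquad w_2'=-\sqrt\nu\,w_1-\tfrac i2sw_2.
\end{equation}
Eliminating $w_2$, we get
\begin{equation}\label{weber}
w_1''+(s^2/4+\nu-i/2)w_1=0.
\end{equation}
We take for $w_1$ a multiple of the solution $D_{i\nu}(e^{-i\pi/4}s)$. The classical expansions (\cite[\S\S16.5, 16.52]{WW}) show that, for a suitable normalization,
\begin{equation}\label{asy}
F(s):=e^{-is^2/4}w_1(s)=s^{i\nu}\left(1+O(1/|s|)\right),\qquad-\pi/4\le\arg s\le\pi.
\end{equation}
Also $w_2=\nu^{-1/2}e^{is^2/4}F'$. Thus $w\to0$ as $\Re s\to+\infty$ with $\Im s>0$ fixed. A decaying solution is unique up to a factor, so $\lambda\in\mathcal Z(\alpha)$ exactly when $F(2\lambda/\sqrt\alpha)=0$. By \eqref{asy} there are finitely many such zeros in $\C_+$, and by \eqref{weber} they are simple. We now count them, assuming $\nu\ge\frac12$.

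\emph{Step 1: an integral formula.} For real $s$ we have $|w_1|^2+|w_2|^2=1$. Write $w_1\bar w_2=p_1-ip_2$ and $p_3=|w_1|^2-|w_2|^2$. By \eqref{lz},
\begin{equation}\label{spin}
p_1'=sp_2-\sqrt\nu\,p_3,\qquad p_2'=-sp_1,\qquad p_3'=4\sqrt\nu\,p_1,
\end{equation}
and $p\to(0,0,1)$ as $s\to+\infty$. We claim that for $s\ge0$ and some $c>0$,
\begin{equation}\label{rep}
p_1=c\int_0^{\pi/2}\sqrt{\tan\theta}\;e^{-\frac{s^2}2\tan\theta-2\nu\theta}d\theta,\qquad
p_2=c\int_0^{\pi/2}\sqrt{\cot\theta}\;e^{-\frac{s^2}2\tan\theta-2\nu\theta}d\theta.
\end{equation}
The right sides satisfy $p_2'=-sp_1$. For $s>0$ they also satisfy $p_1''+(s^2+4\nu)p_1-p_2=0$, because the corresponding integrand equals
\[
-2c\,\partial_\theta\Big(\sqrt{\tan\theta}\;e^{-\frac{s^2}2\tan\theta-2\nu\theta}\Big).
\]
Together with $p_3=(sp_2-p_1')/\sqrt\nu>0$, they therefore solve \eqref{spin}. This linear system conserves $4p_1^2+4p_2^2+p_3^2$. So for a suitable $c$ the solution just constructed tends to $(0,0,1)$, and there is only one solution with this limit. This proves \eqref{rep}. In particular, $w_1w_2\neq0$ on $[0,\infty)$.

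\emph{Step 2: the bound $0<p_1/p_2\le3/5$.} The ratio $p_1/p_2$ is a weighted mean of $\tan\theta$. Multiplying the weight by a decreasing function lowers this mean. So the ratio is at most its value $\kappa$ for $s=0$ and $\nu=\frac12$. Substituting $\theta=\frac\pi4\pm t$, we find
\[
\frac{1-\kappa}{1+\kappa}=\int_0^{\pi/4}\frac{\sin t\,\sinh t}{\sqrt{\cos2t}}\,dt\ \Big/\int_0^{\pi/4}\frac{\cos t\,\cosh t}{\sqrt{\cos2t}}\,dt.
\]
This is a weighted mean of $\tan t\tanh t$, and $\tan t\tanh t\ge\sin^2t$ on $[0,\pi/4]$. Removing the increasing factor $\cosh t$ from the weight lowers the mean of $\sin^2t$. The substitution $\sqrt2\sin t=\sin t'$ shows that the resulting mean is $\frac14$. Hence $\kappa\le\frac35$.

\emph{Step 3: the winding number.} The functions $w_1(-r)$, $w_1(r)$ and $\overline{w_2(r)}$ of the real variable $r$ all solve \eqref{weber}. The last two are independent, and $w_2(r)\to0$ as $r\to+\infty$. By \eqref{asy}, for $r\ge0$,
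\[
F(-r)=e^{-\pi\nu}F(r)\left(1+\varrho(r)\right),\qquad\varrho=\text{const}\cdot\bar w_2/w_1.
\]
Setting $r=0$ gives $\varrho(0)=e^{\pi\nu}-1$. By \eqref{lz},
\[
\frac{\varrho'}{\varrho}=-\frac{\sqrt\nu}{w_1\bar w_2}=-\sqrt\nu\,\frac{p_1+ip_2}{p_1^2+p_2^2}.
\]
Thus $\varrho$ turns clockwise, and $|\varrho|$ decreases strictly to zero. By Step 2, after $\varrho$ has turned through an angle $\vartheta$ we still have
\[
|\varrho|\ge(e^{\pi\nu}-1)e^{-3\vartheta/5}.
\]
Note that $e^{2\pi/3}-1>e^{3\pi/5}$. Hence, if $\nu\ge\frac23(2n-1)$, the curve $\varrho$ crosses $(-\infty,-1)$ at least $n$ times, and $1+\varrho$ makes at least $n$ clockwise turns around zero.

We apply the argument principle to $F$ on a large half-disc in $\C_+$. By \eqref{asy}, the change of $\arg F$ along the arc tends to zero with increasing radius. Along the diameter, the change of $\arg F$ is opposite to that of $\arg(1+\varrho)$. Hence $F$ has at least $n$ zeros in $\C_+$. If $\varrho$ passes through $-1$, it does so only once and transversally. An indentation of the contour then either adds one turn or adds none, so the conclusion is unchanged.
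\end{proof}

\begin{proof}[Verification of Remark \ref{Rex}]
For $\pi/2<\ell<\pi$ the square well is generic and has exactly two eigenvalues $e_j=-\kappa_j^2/2$. As $\ell\downarrow\pi/2$ we have $\kappa_2\to0$ and $\|\phi_2\|_{\bL^\infty}\to0$. So $a_{12},a_{22}\to0$, and both $k$ and $\kappa_1$ tend to
\[
\kappa=(\pi^2/4-p^2)^{1/2},\qquad\text{where }\cos p=2p/\pi.
\]
Here $0.9<p<1$, so that $1.46<\kappa^2<1.66$. Since $0<a_{11}\le\|\phi_1\|_{\bL^\infty}^2=\kappa_1/(1+\kappa_1)$, the limit of $2d/k$ lies in $(0,1)$.

By symmetry $|c_+|=|c_-|$. So it remains to show that $\int G\psi\ne0$, where $\psi$ is the even solution of $H\psi=\omega_*\psi$ with $\psi(0)=1$. It is enough to do this in the limit, with the eigenfunctions renormalized. On $[0,1]$ the limiting functions are
\[
\phi_1=\cos px,\qquad\phi_2=\sin\frac{\pi x}2,\qquad\psi=\cos bx,\qquad b=(\pi^2/4+\kappa^2)^{1/2}\in(1.98,2.04).
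\]
For $x>1$ we have $\phi_1=e^{-\kappa(x-1)}\cos p$ and $\phi_2=1$. Therefore
\[
\int_0^1G\psi\le\int_0^1\sin^2\frac{\pi x}2\,\cos\frac{\pi x}2\,dx=\frac2{3\pi}<0.22,
\qquad
\int_1^\infty G\psi=\cos p\;\frac{\kappa\cos b-b\sin b}{2\kappa^2}<-0.28.
\]
The sum is negative, as required.
\end{proof}

\end{document}
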